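\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\lo}{\mathrm{low}}
\newcommand{\ini}{\mathrm{in}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}
\title[Asymptotic stability of rotating waves]{Asymptotic stability of rotating waves for the semigeostrophic equations in two dimensions}
\author{Claude}
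\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the semigeostrophic equations in the plane near their rotating waves, the convex solutions of
$$\det D^2u=f(u).$$
We consider analytic waves with strictly monotone angular velocity and arbitrary density contrast. We show that small analytic perturbations with $N$-fold symmetry, $N$ large, generate global solutions whose Hessians stay bounded for all time. These solutions converge to a nearby rotating wave, and so does the physical velocity. The proof uses norms whose radius of analyticity depends on time and position, which lets us handle the vanishing of the shear at the center of the wave.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the long-time behavior of solutions to the semigeostrophic equations (SGEs). In dual coordinates, and in a frame rotating at unit speed, they read
\begin{equation}\label{SG}
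\partial_t\rho+\dv(\rho\nabla^\perp u)=0,\qquad \det D^2u=\rho\qquad\text{in }\R^2,
\end{equation}
where $u$ is convex in space and $\nabla^\perp=(-\partial_2,\partial_1)$. (A reflection gives the sign convention of \cite{MS}.) The steady states of \eqref{SG} are called rotating waves, and they solve $\det D^2u=f(u)$. For $f$ between positive constants, Mooney-Sen \cite{MS} proved that these waves are locally $C^{1,1}$, and that the global ones with an isolated minimum are radial after an affine change of variable. They asked whether rotating waves are stable and what can be said about the long-time behavior of the SGEs, which they suggested might be quite regular. We answer both questions for symmetric analytic perturbations.

Since \eqref{SG} is invariant under translations and $SL(2)$, we consider a radial wave $\bar u$. Put $\sigma=\log r$ and $\bar u_r=r\Omega(\sigma)$. Then $\Omega$ is the angular velocity, $D^2\bar u$ has eigenvalues $\Omega$ and $\Omega+\Omega'$, and the density is $\bar\rho=\Omega(\Omega+\Omega')$. We call the wave \emph{admissible} with constant $C_0\ge1$ if $\Omega$ is holomorphic in $\{|\operatorname{Im}\sigma|<1/C_0\}$ and
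\begin{equation}\label{adm}
\begin{gathered}
|\Omega|\le C_0,\qquad |\Omega''|\le C_0|\Omega'|\quad\text{in this strip},\\
|\Omega'(0)|\ge 1/C_0,\qquad \min\{\Omega,\Omega+\Omega'\}\ge1/C_0\quad\text{on }\R.
\end{gathered}
\end{equation}
An example is $\bar\rho=1+c(1+r^2)^{-2}$ with any $c>-1$, $c\ne0$, for which $\Omega^2=1+c/(1+r^2)$.

We now state the main result. It is convenient to start at time $t=1$, and to write $\fw=\min\{r,1/r\}^5$.

\begin{theorem}\label{Main}
Let $\bar u$ be admissible and let $K=3C_0+6$. For each integer $N\ge N_0(C_0)$ there are $\e_0,C>0$, depending on $C_0$ and $N$, with the following property. Let $\omega_\ini(\sigma,\theta)$ be real, $2\pi/N$-periodic in $\theta$ and of mean zero in $\theta$. Assume that it extends holomorphically to $|\operatorname{Im}\sigma|,|\operatorname{Im}\theta|<1/C_0$ with
$$|\omega_\ini|\le\e\, e^{-K|\operatorname{Re}\sigma|},\qquad \e\le\e_0.$$
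Then \eqref{SG} has a solution on $[1,\infty)\times\R^2$ with $\rho(1)=\bar\rho+\omega_\ini$, and:
\begin{enumerate}[label=\Roman*.]
\item For all times,
$$|D^2u-D^2\bar u|\le C\e\,\fw.$$
Away from the origin the solution is classical and analytic in space. If $\rho(1)\in C^\infty(\R^2)$, then $\rho(t),u(t)\in C^\infty(\R^2)$ for all $t$.
\item There is a radial rotating wave $u_\infty$, with angular velocity $\Omega_\infty$, such that
$$|\partial_r(u-u_\infty)|\le \frac{C\e\, r\fw}{t},\qquad |r^{-1}\partial_\theta u|\le\frac{C\e\, r\fw}{t^2}.$$
\item As $t\to\infty$, $\rho(t)\rightharpoonup\det D^2u_\infty$. There are a profile $\rho_*(r,\theta)$ and a phase $\Phi(t,r)=t\Omega_\infty+O(\e\log(e+t))$ such that
$$|\rho(t,r,\theta+\Phi(t,r))-\rho_*(r,\theta)|\le C\e\,\fw/t.$$
\end{enumerate}
\end{theorem}

The density $\bar\rho$ need not be monotone or close to a constant, and no spectral hypothesis is made. The constants depend on the wave only through $C_0$, so radial perturbations that preserve \eqref{adm} can be absorbed into $\bar u$. The symmetry and the analyticity of the perturbation are real restrictions of our method.

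In the rotating frame, the physical velocity at the point $\nabla u$ is
$$\mathbf u=\partial_t\nabla u+D^2u\,\nabla^\perp u$$
(see \cite{ACDF} and \cite[Section 7]{MS}). Although it contains $D^2u$, which is only claimed to converge weakly, it converges strongly.

\begin{theorem}\label{Main2}
The solution in Theorem \ref{Main} is the only weak solution with its initial density for which $\|D^2u\|_{L^\infty}$ and $\|\nabla(u-\bar u)\|_{L^2}$ are locally bounded in time. If $\mathbf u_\infty=\Omega_\infty\nabla^\perp u_\infty$ is the physical velocity of the limiting wave, then
$$\|\mathbf u(t)-\mathbf u_\infty\|_{L^2(\R^2)}\le C\e/t\qquad\text{for a.e. }t.$$
\end{theorem}

Global weak solutions of the SGEs were constructed by Benamou-Brenier \cite{BB} in dual coordinates and by Ambrosio-Colombo-De Philippis-Figalli \cite{ACDF} in physical coordinates. Loeper \cite{Lo} obtained smooth solutions for a short time, and McCann-Oberman \cite{MO} found explicit solutions with quadratic potentials. Global regularity on the torus was announced in the preprint \cite{Ch}, but as far as we know it is still regarded as open. To our knowledge, Theorem \ref{Main} is the first nonlinear asymptotic stability theorem for the SGEs.

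The mechanism behind II. is inviscid damping. For 2D Euler, nonlinear inviscid damping was proved near the Couette flow by Bedrossian-Masmoudi \cite{BM}, near monotone shear flows by Ionescu-Jia \cite{IJ1} and Masmoudi-Zhao \cite{MZ}, and near a point vortex by Ionescu-Jia \cite{IJ2}. He-Iyer-Zhao \cite{HIZ} treat perturbations of the Couette flow that reach a boundary. In these works the shear is nondegenerate on the support of the perturbation. For a smooth vortex it vanishes at the center. The linearized Euler equations near such a vortex are studied in \cite{BCV} and \cite{IJ3}, and the latter paper isolates an obstacle to a nonlinear theory: the vorticity has no uniformly smooth profile. We face the same degeneracy, and in addition the velocity depends nonlinearly on the density.

The proof has three main ingredients. The first is to ask for very little analyticity. At a radius where the accumulated shear is $\tau=t|\Omega'|$, we let the radius of analyticity of the profile in $\sigma$ decay like $\Lambda\log\tau/(N\tau)$. For large $\Lambda$ this pays for the nonlinear resonances (the ``echoes'' of \cite{BM}). For $N\gg\Lambda$ it varies so slowly in space that it does not disturb elliptic estimates, even where the shear degenerates. The second is a form of the Monge-Amp\`ere equation in which every error term contains the velocity perturbation or its \emph{angular} derivative. Such terms are harmless at resonances. The third is the use of $L^1$ norms in frequency and time, which reduces the global problem to one contraction.

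The moving coordinates, and the idea of weighting resonant and nonresonant modes differently, come from \cite{BM}. Norms built on Taylor coefficients with a shrinking radius appear in work on Landau damping \cite{MV}, \cite{GNR}. High rotational symmetry was used as a source of smallness by Elling \cite{El}.

The paper is arranged in the following way. Section \ref{sec:pre} rewrites \eqref{SG} in moving coordinates. Section \ref{sec:norms} introduces the norms and shows that they dissipate. Section \ref{sec:MA} solves the Monge-Amp\`ere equation in these norms, and Section \ref{sec:global} constructs the global solution. Theorems \ref{Main} and \ref{Main2} are proved in Section \ref{sec:proofs}. Section \ref{sec:open} lists some open questions.

\section{Preliminaries}\label{sec:pre}
We call a constant universal if it depends only on $C_0$. Until Section \ref{sec:proofs}, the constants $C$ and those in $\lesssim$ and $\sim$ are universal, and $N$ is larger than a universal constant. We write $\jb{x}=(1+|x|^2)^{1/2}$. The angular mean is $\Pi_0$, and $\Pi=I-\Pi_0$.

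By \eqref{adm}, in a strip of universal width we have $|\Omega|\sim1$ and
\begin{equation}\label{Slow}
e^{-C_0|\sigma|}\lesssim|\Omega'|\lesssim1.
\end{equation}
We assume that $\Omega'>0$ on $\R$. If $\Omega'<0$, use $|\Omega'|$ in all the weights below and change the sign of $k$ in the definition of $\xi_\tau$. Nothing else changes.

\subsection{Polar coordinates}
Let $A=r^{-2}u_\sigma$ and $B=r^{-2}u_\theta$. A pair $(A,B)$ with $\Pi_0B=0$ comes from a function $u$ exactly when
\begin{equation}\label{curl}
B_\sigma+2B=A_\theta.
\end{equation}
In the polar frame, $D^2u$ has diagonal entries $A+A_\sigma$ and $A+B_\theta$ and off-diagonal entry $A_\theta-B$. Thus \eqref{SG} becomes
\begin{gather}
(A+A_\sigma)(A+B_\theta)-(A_\theta-B)^2=\rho,\label{MA}\\
\rho_t+A\rho_\theta-B\rho_\sigma=0.\label{tr}
\end{gather}
Using \eqref{curl} and integrating by parts in $\theta$, we find
\begin{equation}\label{means}
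\begin{aligned}
\Pi_0\det D^2u&=(1+\tfrac12\partial_\sigma)\Pi_0(A^2+B^2+2AB_\theta),\\
\Pi_0(A\rho_\theta-B\rho_\sigma)&=-(2+\partial_\sigma)\Pi_0(B\rho).
\end{aligned}
\end{equation}
We look for a solution of the form
\begin{equation}\label{ansatz}
A=V+\frac{p+P_2}{N},\qquad B=\frac{P_1}{N},\qquad \rho=V^2+VV_\sigma+\omega.
\end{equation}
Here $V$ and $p$ are radial, while $P=(P_1,P_2)$ and $\omega$ have angular mean zero. We choose $p$ so that $\Pi_0(A^2+B^2+2AB_\theta)=V^2$, namely
\begin{equation}\label{p}
p=\frac{-Q}{V+\sqrt{V^2-Q/N}},\qquad Q=\frac1N\Pi_0\big(2P_2\partial_\theta P_1+P_1^2+P_2^2\big).
\end{equation}
By \eqref{means}, the mean of \eqref{MA} then holds, and the mean of \eqref{tr} holds if
\begin{equation}\label{Vt}
NV\partial_tV=\Pi_0(P_1\omega).
\end{equation}

\subsection{Moving coordinates}
Given functions $H(t,v)$ and $Y(t,v)$, define $(z,v)\in\mathbb T\times\R$, where $\mathbb T=\R/2\pi\mathbb Z$, by
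$$N\sigma=v+Y,\qquad N\theta=z+tN\Omega(v/N).$$
Until Section \ref{sec:proofs}, $\Omega$ and $\bar\rho$ are evaluated at $v/N$. Set
$$S=\Omega'(v/N),\qquad V=\Omega+SH/N,\qquad g=H/t,\qquad J=1+Y_v,$$
$$T=\partial_v-tS\partial_z,\qquad F=J\omega,\qquad \phi=\partial_z^{-1}P_1,\qquad \{\phi,G\}=\phi_vG_z-\phi_zG_v.$$
Then $\partial_\theta=N\partial_z$ and $\partial_\sigma=NJ^{-1}T$. In particular
\begin{equation}\label{f}
\tilde\rho:=\rho-\bar\rho=V^2+J^{-1}\big(V(S+(SH)_v)+F\big)-\bar\rho.
\end{equation}
Our unknowns are $(F,H,Y)$. At each time they determine $P$ through
\begin{equation}\label{ell}
\begin{aligned}
TP_1&=J\Big(\partial_zP_2-\frac2NP_1\Big),\\
TP_2&=J\,\Pi\Big(\frac{\rho+(\partial_zP_2-P_1/N)^2}{A+\partial_zP_1}-A\Big).
\end{aligned}
\end{equation}
They evolve by
\begin{equation}\label{ev}
\begin{aligned}
F_t&=\cR_1:=\bar\rho_v\phi_z-(gF)_v-pF_z-\Pi\Big(\frac2N\phi F_z+\{\phi,\tilde\rho\}\Big),\\
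H_t+g&=\cR_2:=\frac{\Pi_0(\phi_z\omega)}{SV}-g\,\frac{(SH)_v}{S},\\
Y_t+g&=\cR_3:=-gY_v.
\end{aligned}
\end{equation}

\begin{lemma}\label{equiv}
Consider a real solution of \eqref{ell}, \eqref{ev} that is smooth in space, with $(F,H,Y)$ locally absolutely continuous in time with values in $C^2$. If $Y$ is bounded and $J$, $V$ and $A+\partial_zP_1$ are positive, then it gives a solution of \eqref{curl}--\eqref{tr} in $\R^2\setminus\{0\}$.
\end{lemma}
\begin{proof}
The first equation in \eqref{ell} is \eqref{curl}. The second says that $(\det D^2u-\rho)/(A+B_\theta)$ is radial. The numerator has mean zero, so it vanishes. This is \eqref{MA}.

The last equation in \eqref{ev} is $Y_t=-gJ$. It implies that $\partial_t+V\partial_\theta$ becomes $\partial_t+g\partial_v$ in the new coordinates. Hence the second equation in \eqref{ev} is \eqref{Vt}. From \eqref{ell} we have
\begin{equation}\label{Tphi}
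T\phi=J(P_2-2\phi/N),
\end{equation}
so \eqref{tr} takes the form
\begin{equation}\label{tr2}
(\partial_t+g\partial_v)\rho+(p+2\phi/N)\rho_z+J^{-1}\{\phi,\rho\}=0.
\end{equation}
Multiply by $J$, apply $\Pi$, and use $J_t+(gJ)_v=0$. The result is the first equation in \eqref{ev}.
\end{proof}

\section{Weights and dissipation}\label{sec:norms}

\subsection{Weights for a constant shear}
For $\tau>0$ and $\xi=(k,\eta)\in\mathbb Z\times\R$, let
$$\xi_\tau=(k,\eta-k\tau),\qquad d=\min_{l\in\mathbb Z\setminus\{0\}}|\eta-l\tau|,\qquad \ell=\jb\tau+|k|,$$
$$\varpi=\varpi_0+\varpi_1,\qquad\varpi_0=\frac{\jb\eta\log(e+\tau)}{\jb\tau^2},\qquad\varpi_1=\frac{\jb\eta}{\jb\tau\jb d}.$$
Let $m=1+\tau/|\xi_\tau|$ if $k\neq0$, and $m=1$ if $k=0$. The weight $m$ is large on the resonant modes, where $\eta\approx k\tau$. Shifting $\eta$ by $\eta'$ changes $m$ by at most a factor $C\jb{\eta'}$, and $\varpi$ by at most a factor $C\jb{\eta'}^2$.

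\begin{lemma}
For $k\ne0$ we have
\begin{gather}
|k|\jb\tau\lesssim|\xi||\xi_\tau|,\label{B1}\\
\Theta(\xi):=\frac{|\xi|}{\jb\tau|\xi_\tau|}\lesssim\varpi,\label{B2}\\
|k|m\lesssim\min\{\ell,|\xi|\},\qquad \ell\lesssim m|\xi_\tau|,\qquad m\lesssim1+\tau\varpi.\label{B3}
\end{gather}
\end{lemma}
\begin{proof}
The bound \eqref{B1} follows from $|k|\tau\le|\eta|+|\eta-k\tau|$. Since $|\xi_\tau|\ge\jb d$, we have $\Theta\lesssim\varpi_1$ when $|k|\le2|\eta|$. Otherwise $|\xi_\tau|\gtrsim|k|\jb\tau$ and $\Theta\lesssim\varpi_0$. The first two bounds in \eqref{B3} follow from $|\xi_\tau|\ge|k|$ and \eqref{B1}. For the last one, $m\le3$ if $\tau\le1$ or $|\eta|\le\tau/2$, and otherwise $|\xi_\tau|^{-1}\lesssim\varpi_1$.
\end{proof}

The next weight drops quickly at each resonance and recovers slowly in between.

\begin{lemma}\label{mu}
There are a locally Lipschitz function $\mu(\tau,\eta)>0$ and an absolute constant $M$ such that $\mu(\tau,0)=1$ and
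\begin{gather}
\mu(\tau,\eta+\eta')\lesssim\jb{\eta'}^M\mu(\tau,\eta),\qquad \mu(c\tau,c\eta)\sim\mu(\tau,\eta)\quad(\tfrac12\le c\le2),\label{mu1}\\
\partial_\tau\log\mu+|\partial_\tau\log m|\le-\varpi+C\varpi_0.\label{mu2}
\end{gather}
\end{lemma}
\begin{proof}
Put $\nu=\max\{|\eta|/\tau,1/2\}$, $\mathsf s=\sin\pi\nu$, $\mathsf c=\cos\pi\nu$, and
$$\Upsilon=\mathsf c\,\arsinh\big((\tau-1)_+\mathsf s\big).$$
Shifting $\eta$ by $\eta'$ changes the argument of $\arsinh$ by at most $\pi|\eta'|$, and changes $\mathsf c$ by at most $\pi\min\{1,|\eta'|/\tau\}$. We have
$$|\arsinh x-\arsinh y|\le2\arsinh\tfrac{|x-y|}{2},\qquad \min\{1,\tfrac h\tau\}\log(2+\tau)\le\log(2+h)$$
for $h\ge0$. So $\Upsilon$ changes by at most $C\log(2+|\eta'|)$. Scaling $(\tau,\eta)$ by $c$ fixes $\nu$ and changes $\Upsilon$ by a bounded amount.

If $\tau>1$ and $\nu>1/2$, then
\begin{align*}
\partial_\tau\Upsilon&=-\frac{\pi\nu}{\tau}\Big(\frac{(\tau-1)(1-\mathsf s^2)}{\jb{(\tau-1)\mathsf s}}-\mathsf s\arsinh((\tau-1)\mathsf s)\Big)+\frac{\mathsf{cs}}{\jb{(\tau-1)\mathsf s}}\\
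&\le-\frac{\pi\nu}{\jb{\tau\mathsf s}}+\frac{C\nu\log(e+\tau)}{\tau}.
\end{align*}
Since $|\tau\mathsf s|\le\pi d$, this gives $\partial_\tau\Upsilon\le-\varpi_1/3+C\varpi_0$. The same holds in the remaining region, where $\Upsilon=0$ and $\varpi_1\lesssim\varpi_0$. Finally, for $k\neq0$ we have $|\partial_\tau m|\le|\xi|/|\xi_\tau|^2$, so $|\partial_\tau\log m|\le\Theta\lesssim\varpi$. We take $\mu=e^{C_1\Upsilon}$ with $C_1$ large.
\end{proof}

\subsection{A variable radius of analyticity}
Let $L=\sqrt N$. Let $\Lambda\in[1,L]$ be a parameter, to be fixed in Lemma \ref{diss}. Until then, constants do not depend on $\Lambda$. Define
$$b(\tau)=\frac{\log(e^2+\tau)}{e^2+\tau},\qquad\beta(t,v)=\Lambda\, b(tS(v)),\qquad\gamma=-\beta_t/\beta>0.$$
To a smooth function $G(z,v)$ we associate the formal power series of $G(z,v+\zeta\beta)$,
$$G^\zeta=\sum_{n\ge0}\zeta^nG_n,\qquad G_n=\frac{\beta^n\partial_v^nG}{n!}.$$
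The map $G\mapsto G^\zeta$ is multiplicative, and
\begin{equation}\label{conj}
\partial_vG^\zeta=(1+\zeta\beta_v)(G_v)^\zeta,\qquad TG^\zeta=(1+\zeta\beta_v)(TG)^\zeta+E\,\partial_zG^\zeta,
\end{equation}
where $E=t((1+\zeta\beta_v)S^\zeta-S)$.

We work on the cells $I_j=\{|v-v_j|\le5L\}$, where $v_j=jL$ and $j\in\mathbb Z$. We write $S_j,\beta_j,\gamma_j$ for the values at $v_j$, and $\tau_j=tS_j$. A function or series $\sum\zeta^na_n(v)$ is said to be $\cO(\alpha)$ on $I_j$ if
$$\sum_n\sup_{I_j}L^i|\partial_v^ia_n|\le C_i\,\alpha\qquad\text{for all }i\ge0.$$

\begin{lemma}\label{slowcoef}
The following hold on $I_j$, uniformly in $t$ and $j$.
\begin{enumerate}[label=(\alph*)]
\item $h/h(v_j)=1+\cO(1/L)$ for $h=S^{\pm1},\beta^{\pm1},\gamma$. Also $\beta_v/\beta=\cO(1/N)$ and $\beta_v=\cO(1/L)$.
\item If $h$ is holomorphic and $|h|\le\alpha$ in a disc of universal radius about $v_j/N$, then $h(v/N)^\zeta=h(v_j/N)+\cO(\alpha/L)$.
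\item $E=\cO(1/L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{adm} and Cauchy's estimates, $|\partial_v^iS|\lesssim i!\,(C/N)^iS$. Moreover $|(\tau\partial_\tau)^ib|\le C_ib$, and likewise for $|b'|$. Hence $|\partial_v^ih|\le C_iN^{-i}h$ for the functions in (a). This proves (a), since $\beta\le\Lambda\le L$. In (b), Cauchy's estimates bound the $n$th coefficient by $\alpha(C\Lambda/N)^n$, and each derivative gains a factor $C(n+1)/N$.

For (c) we write, with $\tau=tS$,
$$E=\sum_{n\ge1}\zeta^n\Lambda^n\,\partial_v\Big(\tau b(\tau)^n\,\frac{\partial_v^{n-1}S}{n!\,S}\Big).$$
If $n\ge2$, then $\tau b^n\lesssim1$. If $n=1$, then $\tau b$ is unbounded, but $(\tau\partial_\tau)^i(\tau b)$ is bounded for every $i\ge1$. So the $n$th coefficient is at most $(C\Lambda/N)^n$, and derivatives behave as in (b).
\end{proof}

Part (c) is the reason for the choice of $b$. It would fail for a radius that decays more slowly than $\log\tau/\tau$.

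\subsection{The norms}
On $I_j$ we use the coordinate $q_j=S_j^{-1}\int_{v_j}^vS$, in which
\begin{equation}\label{Tj}
T=\frac S{S_j}(\partial_{q_j}-\tau_j\partial_z).
\end{equation}
For a function $G(z,q_j)$ with Fourier transform $\hat G(k,\eta)$ and a weight $W$, let
$$[G]_{j,W}=\sum_k\int W(k,\eta)\,|\hat G(k,\eta)|\,d\eta.$$
Inside $[\,\cdot\,]_{j,W}$, all weights are evaluated at $\tau=\tau_j$ and $S=S_j$. We set
$$\cB_0=e^{(1+1/t)\jb k}\jb\xi^{M+10},\qquad \cB=\jb\xi^{M+10}\mu\,\cB_0,\qquad \cD=S\varpi+\jb k\,t^{-2}.$$
Fix $\chi\in C_c^\infty(-1,1)$ such that the functions $\chi_j=\chi(v/L-j)$ sum to $1$, and let $\tilde\chi_j=\chi_{j-1}+\chi_j+\chi_{j+1}$. Let $w_j=e^{-(K-1)|v_j|/N}$. By \eqref{Slow},
\begin{equation}\label{w}
w_j\lesssim S_j^3\,e^{-5|v_j|/N}.
\end{equation}
At time $t$, the norm of a series $\sum\zeta^nG_n$ with weight $W$ is
$$\sum_{n\ge0}\sum_{j\in\mathbb Z}w_j^{-1}[\chi_jG_n]_{j,\cB W}.$$
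For a function $G$, we let $\|G\|_W$ be the norm of $G^\zeta$, and we omit $W$ when $W=1$. Replacing $\cB W$ by $\cB_0$ defines $\|G\|_\lo$. These norms define Banach spaces.

Each weight $W$ that we use satisfies
\begin{equation}\label{tame}
W(k,\eta+\eta')\lesssim\jb{\eta'}^CW(k,\eta),
\end{equation}
and changes by a bounded factor when $(\tau,S,\eta)$ is multiplied by $c\in[1/2,2]$. If $\xi=\xi'+\xi''$, we write $\xi_+$ and $\xi_-$ for the longer and the shorter of $\xi',\xi''$. By \eqref{mu1},
\begin{equation}\label{sub}
\cB(\xi)\lesssim\jb{\xi_-}^{-10}\cB(\xi_+)\cB_0(\xi_-),\qquad \jb\xi^{10}\cB_0\lesssim\cB.
\end{equation}

\begin{lemma}\label{calc}
The following rules hold.
\begin{enumerate}[label=(\alph*)]
\item Multiplication by an $\cO(\alpha)$ function supported in $I_j$ has norm $\lesssim\alpha$ for $[\,\cdot\,]_{j,W}$. If $G$ is supported in $I_i\cap I_j$, then $[G]_{i,W}\sim[G]_{j,W}$.
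\item $\|G\|_{\jb\eta W}\sim\|G\|_W+\|G_v\|_W$. If $\Pi_0G=0$, then
$$\|G\|_{|\xi_\tau|W}\lesssim\|G_z\|_W+\|TG\|_W.$$
\item Suppose that, on each cell and for a certain set of pairs $(\xi',\xi'')$,
$$w_jW(\xi'+\xi'')\lesssim\jb{\xi_-}^8\,W'(\xi')W''(\xi'').$$
Then these pairs contribute at most $C\|G'\|_{W'}\|G''\|_{W''}$ to $\|G'G''\|_W$. If $W'=1$ and $|\xi'|\le|\xi''|$ on the set, then $\|G'\|$ may be replaced by $\|G'\|_\lo$. The same holds for $\{G',G''\}$ if the left side is multiplied by $|\xi'\wedge\xi''|$.
\end{enumerate}
All of this remains true, uniformly in $\vartheta\ge0$, if $\cB$ is replaced by $(1+\vartheta\cD)\cB$.
\end{lemma}
\begin{proof}
For a multiplier $a$ as in (a), rescaling $q_j$ by $L$ gives $\int\jb\eta^C|\hat a|\lesssim\alpha$. Now use \eqref{tame}. The coordinates $q_i$ and $q_j$ are affinely related, and passing from $q_j$ to $q_i$ multiplies each of $\tau,S,\eta$ by $S_i/S_j$. This proves (a). Part (b) follows from (a), \eqref{conj}, \eqref{Tj} and Lemma \ref{slowcoef}.

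For (c), insert $\tilde\chi_j$ in both factors on the support of $\chi_j$, and estimate the convolution using \eqref{sub}. The two factors carry $w_j^{-2}$, while the product needs only $w_j^{-1}$. For the bracket we also use $(1+\zeta\beta_v)\{G',G''\}^\zeta=\{G'^\zeta,G''^\zeta\}$. The last assertion holds because $\cD(\xi)\lesssim\jb{\xi_-}^2\cD(\xi_+)$.
\end{proof}

In particular $\|\cdot\|$, $\|\cdot\|_{\jb\eta}$ and $\|\cdot\|_\lo$ are algebra norms, up to a constant. Let $h(\sigma,Z)$ be bounded and holomorphic for universally small $|\operatorname{Im}\sigma|$ and $|Z|$, with $h(\sigma,0)=0$. Expanding in $Z$ and using Lemma \ref{slowcoef}(b), we get
\begin{equation}\label{comp}
\|h(v/N,G)\|\lesssim\|G\|\qquad\text{for small }\|G\|,
\end{equation}
and likewise in the other two norms.

\subsection{A monotone quantity}
The norms weaken as time increases. The next lemma measures the gain.

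\begin{lemma}\label{diss}
There is a universal choice of $\Lambda$ with the following property. If $G$ is independent of time, $W\in\{m,\jb\eta\}$ and $s\ge1$, then
$$\sup_{t\ge s}\|G\|_W(t)+\int_s^\infty\|G\|_{W\cD}(t)\,dt\lesssim\|G\|_W(s).$$
Moreover, $\|G\|_\lo(t)$ is nonincreasing.
\end{lemma}
\begin{proof}
Let $X_{jn}=w_j^{-1}[\chi_jG_n]_{j,\cB W}$. Write $X_{jn}[U]$ for the same quantity with an additional weight $U$. Put $\lambda_j=S_j|b'(\tau_j)|$, so that
$$\partial_t\beta_j=-\Lambda\lambda_j,\qquad\gamma_j=\Lambda\lambda_j/\beta_j,\qquad S_j\varpi_0\sim\lambda_j\jb\eta.$$
We have $\partial_tG_n=-n\gamma G_n$ and $\gamma=\gamma_j(1+\cO(1/L))$. Together with \eqref{mu2}, this gives
\begin{equation}\label{Xdot}
\partial_tX_{jn}\le-X_{jn}[\cD]-\frac{\Lambda\lambda_jn}{2\beta_j}X_{jn}+C\lambda_jX_{jn}[\jb\eta].
\end{equation}
For the decreasing weight $\cB_0$, the same computation shows that each term of $\|G\|_\lo$ is nonincreasing.

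The identity $\partial_vG_n=(n+1)\beta^{-1}G_{n+1}+n(\beta_v/\beta)G_n$ and the bound $\beta_j\le N$ give
$$X_{jn}[\jb\eta]\lesssim\frac{(n+1)X_{j,n+1}+nX_{jn}}{\beta_j}+\sum_{|i-j|\le1}X_{in}.$$
For $|i-j|\le1$ we have $\lambda_i\sim\lambda_j$ and $|\beta_i-\beta_j|\lesssim\Lambda/L\le1$. Fix $\kappa\in(1/2,1)$. Then
\begin{multline*}
\frac d{dt}\sum_{j,n}e^{\beta_j}\kappa^nX_{jn}+\sum_{j,n}e^{\beta_j}\kappa^nX_{jn}[\cD]\\
\le\Big(C-\frac\Lambda2\Big)\sum_{j,n}e^{\beta_j}\kappa^n\lambda_j\Big(1+\frac n{\beta_j}\Big)X_{jn},
\end{multline*}
with $C$ independent of $\Lambda$. To justify the summation, note that $G_n(t)=(\beta(t)/\beta(s))^nG_n(s)$ with $\beta(t)\le\beta(s)$. So on a bounded time interval $X_{jn}(t)\le C'(n+1)^CX_{jn}(s)$ for some $C'$, and the right side converges.

Take $\Lambda=2C$, integrate in time, and let $\kappa\to1$. Since $1\le e^{\beta_j}\le e^\Lambda$, the lemma follows.
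\end{proof}

\section{The Monge-Amp\`ere equation in moving coordinates}\label{sec:MA}
In this section $t$ is fixed, and functions may be complex valued. The linear part of \eqref{ell} is
$$\cL=T+\mathsf A\partial_z+\frac1N\mathsf C,\qquad \mathsf A=\begin{pmatrix}0&-1\\c&0\end{pmatrix},\qquad\mathsf C=\begin{pmatrix}2&0\\0&1+c\end{pmatrix},$$
where $c=\bar\rho/\Omega^2\sim1$.

\begin{lemma}\label{lin}
If $\Pi_0G=0$ and $\|G\|_m<\infty$, then $\cL P=G$ has a unique solution with $\Pi_0P=0$ and $\|P\|_\ell<\infty$. It satisfies $\|P\|_\ell\lesssim\|G\|_m$. The same holds with $(1+\vartheta\cD)\cB$ in place of $\cB$.
\end{lemma}
\begin{proof}
The $k$th Fourier mode in $z$ of a solution to $\cL P=0$ satisfies
$$\frac1k\,\partial_v\operatorname{Im}(P_1\overline{P_2})=c|P_1|^2+|P_2|^2-\frac{3+c}{Nk}\operatorname{Im}(P_1\overline{P_2})\gtrsim|P|^2.$$
So it vanishes if it tends to zero as $|v|\to\infty$. This proves uniqueness.

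By \eqref{conj} we have $(1+\zeta\beta_v)(\cL P)^\zeta=\mathbf LP^\zeta$, where
$$\mathbf L=T-E\partial_z+(1+\zeta\beta_v)\big(\mathsf A^\zeta\partial_z+N^{-1}\mathsf C^\zeta\big).$$
We first find a right inverse of $\mathbf L$ on arbitrary series of mean zero. By Lemma \ref{slowcoef}, on $I_j$,
$$\mathbf L=\frac S{S_j}\cL_j+\cO(1/L)\partial_z+\cO(1/L),\qquad \cL_j=\partial_{q_j}-\tau_j\partial_z+\mathsf A(v_j)\partial_z.$$
The symbol of $\cL_j$ has determinant $-(\eta-k\tau_j)^2-c(v_j)k^2$, so its inverse is bounded by $C/|\xi_\tau|$. Given a series $\mathbf G$, put
$$\mathbf K\mathbf G=\sum_j\tilde\chi_j\,\cL_j^{-1}\Big(\frac{S_j}S\chi_j\mathbf G\Big).$$
Since $\ell\lesssim m|\xi_\tau|$, Lemma \ref{calc}(a) gives $\|\mathbf{KG}\|_\ell\lesssim\|\mathbf G\|_m$. Since $\partial_v\tilde\chi_j=\cO(1/L)$ and $|k|m\lesssim\ell$, it also gives
$$\|\mathbf{LKG}-\mathbf G\|_m\lesssim L^{-1}\|\mathbf G\|_m.$$
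A Neumann series now produces $\mathbf P$ with $\mathbf{LP}=(1+\zeta\beta_v)G^\zeta$ and $\|\mathbf P\|_\ell\lesssim\|G\|_m$.

The constant term $P$ of $\mathbf P$ solves $\cL P=G$. It remains to check that $\mathbf P=P^\zeta$. Since $\inf_v\beta(t,v)>0$, all derivatives of $G$ tend to zero as $|v|\to\infty$. By the equation, so do all derivatives of each Fourier mode of $P$. Now $\mathbf L(\mathbf P-P^\zeta)=0$, so the first nonzero coefficient of $\mathbf P-P^\zeta$ would lie in the kernel of $\cL$. This was excluded above.
\end{proof}

Let
$$\cN=\|F\|_m+\|H\|_{\jb\eta}+\|Y\|_{\jb\eta},$$
and let $\cN_\cD$ be the same sum with the additional weight $\cD$.

\begin{theorem}\label{MAest}
If $\cN$ is universally small, then \eqref{ell} has a unique solution with $\Pi_0P=0$ and $\|P\|_\ell$ small. It depends holomorphically on $(F,H,Y)$, and
\begin{equation}\label{MAb}
\|P\|_\ell+\|\phi\|_{\jb\tau|\xi_\tau|}+\|p\|_{\jb\tau^2}+\|\tilde\rho\|+\|\omega\|\lesssim\cN.
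\end{equation}
With the additional weight $\cD$ on the left, \eqref{MAb} holds with $\cN_\cD$ on the right.
\end{theorem}
\begin{proof}
The bounds on $\tilde\rho$ and $\omega=F/J$ follow from \eqref{f} and \eqref{comp}. When $(P,P_z,p)=0$, the right side of \eqref{ell} equals $(0,F/V)$. Taylor's formula in these variables and the identity $\Pi p=0$ therefore put \eqref{ell} in the form
\begin{equation}\label{ell2}
\cL P=(0,F/V)+\Pi\big(\mathcal E\cdot(P,P_z,p)\big).
\end{equation}
Here the matrix $\mathcal E$ is a function of $v/N$ and $Z=(H,H_v,Y_v,F,P,P_z,p)$ of the type in \eqref{comp}. We estimate the terms using Lemma \ref{calc}(c), assuming that $\|P\|_\ell$ is small.

In $Q=\Pi_0(2P_2\partial_zP_1+N^{-1}(P_1^2+P_2^2))$ the two factors have opposite frequencies in $z$, so $|k'|=|k''|\le|\xi_-|$. Hence
$$\|p\|_{\jb\tau^2}\lesssim\|Q\|_{\jb\tau^2}\lesssim\|P\|_\ell^2,\qquad\|\mathcal E\|\lesssim\cN+\|P\|_\ell.$$
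Next, $1/V-1/\Omega$ is a function of $v$ and $H$ only, so $\|1/V-1/\Omega\|_{\jb\eta}\lesssim\cN$. Since $m(k,\eta'+\eta'')\lesssim\jb{\eta'}m(k,\eta'')$, we get $\|F/V\|_m\lesssim\cN$.

Finally, if $k=k'+k''\neq0$, then $\jb{k''}/|k|\lesssim\jb{\xi_-}$, and so
$$m(\xi)\jb{k''}\le\Big(1+\frac\tau{|k|}\Big)\jb{k''}\lesssim\jb{\xi_-}\,\ell(\xi'').$$
It follows that $\|\Pi(\mathcal E\cdot(P,P_z,p))\|_m\lesssim\|\mathcal E\|\,\|P\|_\ell$.

By Lemma \ref{lin}, equation \eqref{ell2} is thus a fixed point problem for a holomorphic map, bounded by $C(\cN+\|P\|_\ell^2)$ on a ball of universal radius. By Cauchy's estimates this map is a contraction of a smaller ball. This gives existence, uniqueness, holomorphic dependence and $\|P\|_\ell\lesssim\cN$. The bound on $\phi$ follows from \eqref{Tphi} and Lemma \ref{calc}(b).

For the last statement we may assume $0<\cN_\cD<\infty$. Repeat the proof with $\cB$ replaced by $(1+\vartheta\cD)\cB$, where $\vartheta=\cN/\cN_\cD$. The data then have norm $2\cN$, and by uniqueness the solution is the same. Divide the resulting estimate by $\vartheta$.
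\end{proof}

\section{Global solutions}\label{sec:global}

\begin{theorem}\label{global}
Let $N$ be universally large and $\delta$ universally small. Suppose that $F_\ini$ is real, $\Pi_0F_\ini=0$, and $\|F_\ini\|_m\le\delta$ at time $1$. Then \eqref{ell}, \eqref{ev} has a real solution on $[1,\infty)$ with initial value $(F_\ini,0,0)$ and $\sup_t\cN\lesssim\delta$.
\end{theorem}

\begin{proof}
We take the right side of \eqref{ev} as the unknown. Let $\cX$ be the Banach space of complex measurable triples $R=(R_1,R_2,R_3)$, with $\Pi_0R_1=0$ and $R_2,R_3$ independent of $z$, normed by
\begin{align*}
\|R\|_\cX={}&\int_1^\infty\big(\|R_1\|_m+\|R_2\|_{\jb\eta}+\|R_3\|_{\jb\eta}\big)\,dt\\
&+\sup_{t\ge1}\frac1{\log(e+t)}\int_1^ts\,\|R_2\|_\lo\,ds.
\end{align*}
Each norm is taken at the time at which the function is evaluated. Given $R$ with $\|R\|_\cX\le2\delta$, define
$$F=F_\ini+\int_1^tR_1\,ds,\qquad H=tg=\frac1t\int_1^tsR_2\,ds,\qquad Y=\int_1^t(R_3-g)\,ds.$$
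Let $\cR(R)$ be the resulting right side of \eqref{ev}. We claim that
\begin{equation}\label{claim}
\|\cR(R)\|_\cX\lesssim(N^{-1}+\delta)\,\delta.
\end{equation}

\textit{Linear bounds.} By Lemma \ref{diss} and Minkowski's inequality,
$$\|g(t)\|_{\jb\eta}\lesssim t^{-2}\int_1^ts\|R_2\|_{\jb\eta}\,ds,$$
and likewise for the low norm. Therefore
\begin{equation}\label{gb}
\int_1^\infty\|g\|_{\jb\eta}\,dt\lesssim\delta,\qquad\|g\|_\lo\lesssim\delta\,\frac{\log(e+t)}{t^2}.
\end{equation}
So $F_t=R_1$, $H_t=R_2-g$ and $Y_t=R_3-g$ are integrable in time in their respective norms. A second use of Lemma \ref{diss} gives
\begin{equation}\label{Nb}
\sup_t\cN+\int_1^\infty\cN_\cD\,dt\lesssim\delta.
\end{equation}
In particular Theorem \ref{MAest} applies at every time.

\textit{The background term.} By \eqref{adm} we have $|\bar\rho'|\lesssim|\Omega'|$ in a strip, so $(\bar\rho_v)^\zeta=\cO(S_j/N)$ on $I_j$. By \eqref{B3} and \eqref{B2}, $S|k|m\lesssim\jb\tau|\xi_\tau|\cD$. Hence
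\begin{equation}\label{E1}
\|\bar\rho_v\phi_z\|_m\lesssim N^{-1}\cN_\cD.
\end{equation}

\textit{The terms with $\phi$.} Let $\xi=\xi'+\xi''$, where $\xi'$ is the frequency of $\phi$, so that $k'\ne0$. Put $\mathfrak s=|\xi'\wedge\xi''|+|k''|$. We show that
\begin{equation}\label{symb}
\frac{m(\xi)\,\mathfrak s}{\jb\tau|\xi'_\tau|}\lesssim\jb{\xi_-}^5\Big(\varpi(\xi_+)+\frac{\jb{\xi_+}}{\jb\tau^2}\Big).
\end{equation}
If $|\xi'|\le|\xi''|$, then $|\xi'_\tau|^{-1}\lesssim|\xi'|/\jb\tau$ by \eqref{B1}, and $\mathfrak s\lesssim|\xi'|\jb\xi$. The left side is then at most $C|\xi'|^2(\jb\xi\jb\tau^{-2}+\Theta(\xi))$, where the last term is absent if $k=0$. Now use \eqref{B2}.

If $|\xi'|>|\xi''|$, then $\mathfrak s\lesssim|\xi'||\xi''|$. The term $1$ in $m$ contributes at most $C|\xi''|\Theta(\xi')$. The other term is present only for $k\neq0$, and it contributes at most $\mathfrak s/(|\xi_\tau||\xi'_\tau|)$. Suppose that $k''\ne0$. Then $\xi$ and $\xi'$ cannot both be resonant, in the sense that
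$$|\xi_\tau|+|\xi'_\tau|\ge|\xi''_\tau|\gtrsim\jb\tau/|\xi''|.$$
Using also $|\xi'|\lesssim|\xi||\xi''|$, we get
$$\frac{\mathfrak s}{|\xi_\tau||\xi'_\tau|}\lesssim\frac{|\xi'||\xi''|^2}{\jb\tau}\Big(\frac1{|\xi_\tau|}+\frac1{|\xi'_\tau|}\Big)\lesssim|\xi''|^3\big(\Theta(\xi)+\Theta(\xi')\big).$$
If $k''=0$, then $\mathfrak s=|k||\eta''|$, and \eqref{B1} bounds the same quotient by $C|\eta''|\Theta(\xi')$. By \eqref{B2} this proves \eqref{symb}.

The right side of \eqref{symb} is at most $C\jb{\xi_-}^5S^{-2}\cD(\xi_+)$. Since $w_j\lesssim S_j^3$, Lemma \ref{calc}(c) and Theorem \ref{MAest} give
\begin{equation}\label{E2}
\|\phi G_z\|_{m/S}+\|\{\phi,G\}\|_{m/S}\lesssim\delta\,\cN_\cD\qquad\text{for }G=F,\tilde\rho,\omega.
\end{equation}
As $S\lesssim1$, this controls the last term of $\cR_1$. We also have $\Pi_0(\phi_z\omega)=-\Pi_0(\phi\omega_z)$ and $\partial_v\Pi_0(\phi_z\omega)=-\Pi_0\{\phi,\omega\}$. So \eqref{E2} and Lemma \ref{calc}(b) give
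\begin{equation}\label{E3}
\|\Pi_0(\phi_z\omega)/(SV)\|_{\jb\eta}\lesssim\delta\,\cN_\cD.
\end{equation}

\textit{The term with $p$.} Let $\xi'=(0,\eta')$ be the frequency of $p$. Then
$$\frac{w_j\,m(\xi)|k''|}{\jb\tau^2}\lesssim\frac{w_j\jb{\eta'}|k''|}{\jb\tau^2}\,m(\xi'')\lesssim\jb{\xi_-}\,\cD(\xi_+)\,m(\xi''),$$
and therefore
\begin{equation}\label{E4}
\|pF_z\|_m\lesssim\delta\,\cN_\cD.
\end{equation}

\textit{The terms with $g$.} Let $G$ be $F$, $Y_v$ or $(SH)_v/S$. Then $\|G\|_m\lesssim\delta$ and $\|G\|_{m\cD}\lesssim\cN_\cD$. Let $\xi'=(0,\eta')$ be the frequency of $g$. If $|\xi'|\le|\xi''|$, then $\jb\eta m(\xi)\lesssim\jb{\eta'}^2\jb{\eta''}m(\xi'')$. Here we use the low norm of $g$ from \eqref{gb}. Since $\jb\tau\lesssim t$ and $S\log(e+t)\lesssim\log(e+\tau)$,
$$w_j\jb{\eta''}\frac{\log(e+t)}{t^2}\lesssim S\varpi_0(\xi'')\le\cD(\xi'').$$
If $|\xi'|>|\xi''|$, then by \eqref{B3}
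$$\jb\eta m(\xi)\lesssim\jb{\xi''}^2\jb{\eta'}\big(1+t\cD(\xi')\big),$$
and we recall that $tg=H$. The two cases give
\begin{equation}\label{E5}
\|gG\|_{\jb\eta m}\lesssim\delta\big(\cN_\cD+\|g\|_{\jb\eta}\big).
\end{equation}
By \eqref{gb} and \eqref{Nb}, the estimates \eqref{E1} and \eqref{E2}--\eqref{E5} bound the first part of $\|\cR(R)\|_\cX$ as claimed.

\textit{The low norm.} By \eqref{B1} and \eqref{sub}, $|k|\cB_0\lesssim\jb\tau^{-2}\cdot\jb\tau|\xi_\tau|\cB$. Also $w_jS_j^{-1}\jb{\tau_j}^{-2}\lesssim t^{-2}$. Hence
$$\|\cR_2\|_\lo\lesssim\frac{\delta^2}{t^2}+\|g\|_\lo\|H\|_{\jb\eta}\lesssim\frac{\delta^2}{t^2}+\delta\,\frac{\log(e+t)}t\|g\|_{\jb\eta}.$$
By \eqref{gb} we get $\int_1^ts\|\cR_2\|_\lo\,ds\lesssim\delta^2\log(e+t)$. This proves \eqref{claim}.

\textit{Conclusion.} For large $N$ and small $\delta$, the map $\cR$ sends the ball of radius $2\delta$ in $\cX$ into the ball of radius $\delta/2$. Its value at each point $(t,z,v)$ is holomorphic in $R$. Cauchy's formula on complex lines and Minkowski's inequality show that $\cR$ has Lipschitz constant at most $1/2$ on the ball of radius $\delta$. It also preserves real functions. Its fixed point gives the solution.
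\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}
From now on constants may depend on $N$. We use the following observation. Let $u_1,u_2$ be convex with bounded Hessians, with $u_1$ uniformly convex and $\nabla(u_1-u_2)\in L^2$. Then
$$\det D^2u_1-\det D^2u_2=\tfrac12\dv\big(\cof(D^2u_1+D^2u_2)\nabla(u_1-u_2)\big).$$
The coefficient matrix is bounded and uniformly positive, so
\begin{equation}\label{H-1}
\|\nabla(u_1-u_2)\|_{L^2}\le C\|\det D^2u_1-\det D^2u_2\|_{\dot H^{-1}}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Main}]
Put $F_\ini(z,v)=\omega_\ini(v/N,\,z/N+\Omega(v/N))$. This function is holomorphic and bounded by $\e e^{-K|\operatorname{Re}v|/N}$ for $|\operatorname{Im}z|,|\operatorname{Im}v|\le cN$, with $c$ universal. We may assume $cN\ge4\Lambda$. Since $\beta\le\Lambda$, Cauchy's estimates give $\|F_\ini\|_m\le C\e$ at time $1$. So Theorem \ref{global} applies.

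The norms control at least ten derivatives in $(z,v)$ pointwise. By \eqref{MAb}, \eqref{B1} and \eqref{w},
\begin{equation}\label{pt}
|(F,H,Y,\tilde\rho,\omega)|\le C\e\fw,\qquad|P|\le\frac{C\e\fw}t,\qquad|\phi|+|p|\le\frac{C\e\fw}{t^2},
\end{equation}
and the same bounds hold for their first and second derivatives in $(z,v)$. Lemma \ref{equiv} gives a solution of \eqref{SG} away from the origin. It is analytic in space because the norms are finite.

By \eqref{ansatz} and \eqref{pt}, the quantities $\rho$, $A+B_\theta$ and $A_\theta-B$ differ from their values for $\bar u$ by at most $C\e\fw$. By \eqref{MA}, so does $A+A_\sigma$. This is the Hessian bound in I. In particular $u$ extends to a uniformly convex $C^{1,1}$ function on $\R^2$, and \eqref{SG} holds weakly across the origin.

The function $\partial_t\rho=-\dv(\rho\nabla^\perp u-\bar\rho\nabla^\perp\bar u)$ is bounded in $\dot H^{-1}$. So by \eqref{H-1}, $\nabla(u-\bar u)$ is Lipschitz in time with values in $L^2$. With the Hessian bound, this shows that $\nabla u$ is continuous in space and time. Hence the solution is classical away from the origin.

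Suppose that $\rho(1)$ is smooth. The flow of $\nabla^\perp u$ is bi-Lipschitz, so $\rho$ is locally $C^\alpha$. If $\rho$ is locally $C^{i,\alpha}$ on bounded time intervals, then $u$ is locally $C^{i+2,\alpha}$, by Caffarelli's interior $C^{2,\alpha}$ estimate \cite{Ca} and Schauder theory. Then the flow, and with it $\rho$, is locally $C^{i+1,\alpha}$. This proves I.

By \eqref{Vt} and \eqref{pt}, $|\partial_tV|\le C\e\fw/t^2$ at fixed $r$. So $V$ has a limit $\Omega_\infty$, and
\begin{equation}\label{Vinf}
|V-\Omega_\infty|+|A-V|\le C\e\fw/t,\qquad|B|\le C\e\fw/t^2.
\end{equation}
Define $u_\infty$ by $\partial_ru_\infty=r\Omega_\infty$. It is radial and inherits the Hessian bounds of $u$, so it is a rotating wave. This proves II.

The weak convergence in III. follows from II. and the weak continuity of the Monge-Amp\`ere measure. Let $\Phi=\Omega(\sigma)+\int_1^tV\,ds$, where the integral is taken at fixed $r$. By \eqref{Vinf}, $\Phi$ has the stated form. The time derivative of $\rho(t,r,\theta+\Phi)$ is $(\partial_t+V\partial_\theta)\rho$, which is at most $C\e\fw/t^2$ in absolute value by \eqref{tr2} and \eqref{pt}. Integrating from $t$ to $\infty$ proves III.
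\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
Let $(\rho',u')$ be another solution in the stated class. Then
$$\partial_t(\rho-\rho')+\dv\big((\rho-\rho')\nabla^\perp u\big)=-\dv\big(\rho'\nabla^\perp(u-u')\big).$$
The flow of $\nabla^\perp u$ is bi-Lipschitz and preserves area. Duhamel's formula gives
$$\|(\rho-\rho')(t)\|_{\dot H^{-1}}\le\int_1^te^{C(t-s)}\|\rho'\|_{L^\infty}\|\nabla(u-u')\|_{L^2}\,ds.$$
By \eqref{H-1} and Gronwall's inequality, $\rho'=\rho$ and $\nabla u'=\nabla u$.

Now let $U=\cof D^2u$, $\mathbf h=\nabla^\perp u-Vx^\perp$ and $\psi=u_t+Vu_\theta$. We saw above that $\nabla u_t\in L^2$ for a.e. $t$. By \eqref{pt},
$$|\mathbf h|+|\nabla u_\theta|+r^{-1}|u_\theta|\le C\e\,r\fw/t,\qquad|\nabla V|\le C/r.$$
Since $\nabla u_\theta=D^2u\,x^\perp-\nabla^\perp u$, we have
$$\mathbf u=V\nabla^\perp u+\nabla\psi-u_\theta\nabla V+D^2u\,\mathbf h.$$
In view of \eqref{Vinf}, it is enough to prove that $\|\nabla\psi\|_{L^2}\le C\e/t$.

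Differentiating the Monge-Amp\`ere equation gives $\dv(U\nabla u_\theta)=\rho_\theta$ and $\dv(U\nabla u_t)=\rho_t=-\dv(\rho\mathbf h)-V\rho_\theta$. Therefore
$$\dv(U\nabla\psi)=\dv\big(u_\theta U\nabla V-\rho\mathbf h\big)+G,\qquad G=U\nabla V\cdot\nabla u_\theta.$$
We have $|G|\le C\e\fw/t$. The equation shows that $G$ is the divergence of an $L^2$ field, so $\int G=0$. Hence
$$\|G\|_{\dot H^{-1}}\le C\big(\|G\|_{L^2}+\|rG\|_{L^1}\big)\le C\e/t.$$
The energy estimate for $\psi$ completes the proof.
\end{proof}

\section{Further directions}\label{sec:open}
We close with three questions that the argument leaves open.
\begin{enumerate}
\item Can the symmetry assumption be removed? We use large $N$ to make the term \eqref{E1} small and to make the coefficients in Lemma \ref{slowcoef} slowly varying. Without symmetry one would need a spectral condition. One would also have to track the center and the limiting ellipse, since the affine group acts on the set of rotating waves.
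\item Can analyticity be weakened to Gevrey regularity, as in \cite{BM}?
\item Is there an analogue of Theorem \ref{Main} for the three-dimensional SGEs?
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{ACDF} L. Ambrosio, M. Colombo, G. De Philippis, A. Figalli, \emph{Existence of Eulerian solutions to the semigeostrophic equations in physical space: the 2-dimensional periodic case}, Comm. Partial Differential Equations 37 (2012), 2209--2227.
\bibitem{BCV} J. Bedrossian, M. Coti Zelati, V. Vicol, \emph{Vortex axisymmetrization, inviscid damping, and vorticity depletion in the linearized 2D Euler equations}, Ann. PDE 5 (2019).
\bibitem{BM} J. Bedrossian, N. Masmoudi, \emph{Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. IH\'ES 122 (2015), 195--300.
\bibitem{BB} J.-D. Benamou, Y. Brenier, \emph{Weak existence for the semigeostrophic equations formulated as a coupled Monge-Amp\`ere/transport problem}, SIAM J. Appl. Math. 58 (1998), 1450--1461.
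\bibitem{Ca} L. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge-Amp\`ere equation}, Ann. of Math. 131 (1990), 135--150.
\bibitem{Ch} J. Cheng, \emph{Long time existence of smooth solutions to semigeostrophic equations on a torus}, arXiv:1502.07665.
\bibitem{El} V. Elling, \emph{Algebraic spiral solutions of 2d incompressible Euler}, J. Differential Equations 255 (2013), 3749--3787.
\bibitem{GNR} E. Grenier, T. Nguyen, I. Rodnianski, \emph{Landau damping for analytic and Gevrey data}, Math. Res. Lett. 28 (2021), 1679--1702.
\bibitem{HIZ} S. He, S. Iyer, W. Zhao, \emph{Nonlinear inviscid damping of Couette flow with vorticity perturbations supported up to the boundary}, arXiv:2610.29975.
\bibitem{IJ1} A. Ionescu, H. Jia, \emph{Non-linear inviscid damping near monotonic shear flows}, Acta Math. 230 (2023), 321--399.
\bibitem{IJ2} A. Ionescu, H. Jia, \emph{Axi-symmetrization near point vortex solutions for the 2D Euler equation}, Comm. Pure Appl. Math. 75 (2022), 818--891.
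\bibitem{IJ3} A. Ionescu, H. Jia, \emph{Linear vortex symmetrization: the spectral density function}, arXiv:2109.12815.
\bibitem{Lo} G. Loeper, \emph{A fully nonlinear version of the incompressible Euler equations: the semigeostrophic system}, SIAM J. Math. Anal. 38 (2006), 795--823.
\bibitem{MZ} N. Masmoudi, W. Zhao, \emph{Nonlinear inviscid damping for a class of monotone shear flows in a finite channel}, Ann. of Math. 199 (2024), 1093--1175.
\bibitem{MO} R. McCann, A. Oberman, \emph{Exact semi-geostrophic flows in an elliptical ocean basin}, Nonlinearity 17 (2004), 1891--1922.
\bibitem{MS} C. Mooney, A. Sen, \emph{Regularity theory for the equation $\det(D^2u)=f(u)$ in two dimensions}, arXiv:2611.06978.
\bibitem{MV} C. Mouhot, C. Villani, \emph{On Landau damping}, Acta Math. 207 (2011), 29--201.
\end{thebibliography}

\end{document}
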